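# Weil classes on abelian eightfolds and on non-split sixfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weil classes are algebraic on every split abelian eightfold of Weil type with field $\mathbb Q(\sqrt{-3})$. We also prove it for every abelian sixfold of Weil type, of arbitrary discriminant, with field $\mathbb Q(\sqrt{-3})$ or $\mathbb Q(i)$. Brauer induction extends Schoen's cycles from cyclic to non-abelian covers of curves. Covers of $\mathbb P^1$ built from Mitchell's reflection group then uniformize the whole 16-dimensional family of eightfolds.

## 1. Introduction

Let $K\subset\mathbb C$ be an imaginary quadratic field, and let $A$ be a complex abelian variety of dimension $2n$ with $K\subset\operatorname{End}(A)_{\mathbb Q}$. Write $H^1(A,\mathbb C)=H_+\oplus H_-$ for the eigenspaces of $K$. We say that $A$ is of *Weil type* if each of $H_\pm$ meets $H^{1,0}$ in dimension $n$. The rational classes in $\wedge^{2n}H_+\oplus\wedge^{2n}H_-$ are then Hodge classes, called *Weil classes* [W].

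A polarization compatible with $K$ defines a Hermitian form of signature $(n,n)$, with a discriminant in $\mathbb Q^\times/\mathrm{Nm}(K^\times)$. The complete families have dimension $n^2$ and are classified up to isogeny by $n$, $K$ and the discriminant [vG1]. The polarized variety is *split* if its discriminant is $(-1)^n$. Equivalently, the form has an isotropic $K$-subspace of dimension $n$.

### Previous results

Algebraicity of Weil classes was known for the following complete families with $n\ge2$.

- Schoen [S1, S2], van Geemen [vG2] and Koike [K] treated fourfolds and split sixfolds for $\mathbb Q(\sqrt{-3})$ and $\mathbb Q(i)$.
- Markman [M1] treated split fourfolds for every $K$. Other proofs are due to Floccari–Fu [FF] and van Geemen–Rapagnetta [vGR]. The latter explain why their method reaches neither other discriminants nor higher dimensions.
- Markman [M2] treated split sixfolds, and hence all fourfolds, for every $K$.

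A manuscript claiming the split eightfold case [O1] was withdrawn in October 2026 because of a sign error. The preprint [O2] on CM abelian varieties concerns countably many members of each family. We use neither. To my knowledge, algebraicity was not known for any complete family of eightfolds or of non-split sixfolds.

### New results

**Theorem A.**

1. *The Weil classes are algebraic on every split abelian eightfold of Weil type with $K=\mathbb Q(\sqrt{-3})$.*
2. *The Weil classes are algebraic on every abelian sixfold of Weil type with $K=\mathbb Q(\sqrt{-3})$ or $K=\mathbb Q(i)$, whatever its discriminant.*

The cycles come from a theorem that holds in every dimension. Call a complex cohomology class *algebraic* if it is a $\mathbb C$-linear combination of cycle classes. For rational classes this agrees with the usual notion. For a subspace $M\subset H^1(A,\mathbb C)$, let $\det M$ be the line $\wedge^{\dim M}M\subset H^*(A,\mathbb C)$.

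**Theorem B.** *Let a finite group $G$ act faithfully on a smooth connected projective curve $Y$, with all point stabilizers of order at most $2$. Let $JY$ be the Jacobian. For a representation $\rho:G\to GL_r(\mathbb C)$, put*
$$M(\rho)=(H^1(Y,\mathbb C)\otimes\mathbb C^r)^G\subset H^1((JY)^r,\mathbb C).$$
*Then $\det M(\rho)$ is algebraic.*

The cyclic case is due to Schoen [S1]. Abelian étale covers are treated by Patel–Zhang [PZ].

**Corollary C.** *The Hodge conjecture holds for all powers of:*

1. *a very general member of any of the families in Theorem A;*
2. *any connected étale Galois cover, with group $G$, of a very general curve whose genus is sufficiently large in terms of $G$.*

We do not settle other fields, non-split eightfolds, or complete families of dimension ten and higher. For split eightfolds with $K=\mathbb Q(i)$ we obtain a 15-dimensional family inside the 16-dimensional one.

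Brauer induction is used here as in the theory of Artin $L$-functions and their constants [D]. Uniformization by a reflection group, and degeneration along pairs of equal reflections, are modelled on the treatment of $\mathcal A_6$ by $W(E_6)$ in [ADFIO]. Changing the discriminant by multiplying with an abelian surface is an idea of Schoen [S2].

## 2. Algebraic determinants

**Lemma 2.1.** *Let $A,B,A_1,A_2$ be abelian varieties.*

*(a) Let $f\in\operatorname{Hom}(B,A)\otimes\mathbb C$, and suppose that the induced linear map $f^*:H^1(A,\mathbb C)\to H^1(B,\mathbb C)$ is injective on $M$. If $\det M$ is algebraic, so is $\det f^*M$.*

*(b) Let $M_j\subset H^1(A_j,\mathbb C)$, with $\det M_2$ algebraic. Then $\det M_1$ is algebraic if and only if $\det(M_1\oplus M_2)$ is algebraic on $A_1\times A_2$.*

*Proof.* (a) Let $w$ span $\det M$. The map $f\mapsto(\wedge^{\dim M}f^*)w$ is polynomial. On the Zariski dense subset $\operatorname{Hom}(B,A)$ its values lie in the linear subspace of algebraic classes. Hence all its values do.

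(b) Let $w_j$ span $\det M_j$. If $w_1$ is algebraic, so is $w_1\otimes w_2$. For the converse, recall that numerical and homological equivalence agree on complex abelian varieties [L]. So there is an algebraic class $u$ with $\int_{A_2}w_2u=1$. Then $w_1=p_{1*}((w_1\otimes w_2)\cdot p_2^*u)$. ∎

**Lemma 2.2.** *Let $w_t$ be a flat cohomology class in a holomorphic family of polarized abelian varieties over a disc. If $w_t$ is algebraic for all $t\ne0$, then $w_0$ is algebraic.*

*Proof.* After shrinking the disc, the family is projective. The fibre powers of its relative Hilbert scheme have countably many connected components, each proper over the disc. On each component the classes of the parametrized subschemes are constant.

Consider the components for which these classes contain $w$ in their span. Their images are closed analytic subsets, and they cover the punctured disc. Since there are countably many, one image is the whole disc. ∎

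## 3. Proof of Theorem B

We include a proof of Schoen's cyclic case in the form we need.

**Proposition 3.1 (Schoen).** *Let a finite cyclic group $\mu$ act faithfully on a smooth connected projective curve $X$, with stabilizers of order at most $2$. Let $\chi$ be a faithful character of $\mu$. Then the eigenspace $H^1(X,\mathbb C)_\chi\subset H^1(JX,\mathbb C)$ has algebraic determinant.*

*Proof.* If $\mu$ is trivial, the determinant is spanned by the class of a point. So assume that $\mu$ is nontrivial and that the eigenspace is nonzero.

**Free actions.** Let $C=X/\mu$ have genus $g$. The space $H^*(X,\mathbb C)_\chi$ lies in degree one and has dimension $N=2g-2$.

The group $\Gamma=\mu^N\rtimes S_N$ acts on $X^N$. Let $\Gamma_0$ be the kernel of the product map $\Gamma\to\mu$, and put $Z=X^N/\Gamma_0$. If an element of $\Gamma$ fixes a point, then the product of its $\mu$-coordinates along each cycle of its permutation is $1$. All stabilizers therefore lie in $\Gamma_0$, and $Z\to C^{(N)}$ is an étale $\mu$-cover of the symmetric power.

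By the Künneth formula, $H^*(Z,\mathbb C)_\chi$ is the line $\ell$ of alternating tensors in $(H^1(X,\mathbb C)_\chi)^{\otimes N}$.

Consider the canonical system $P=|K_C|\cong\mathbb P^{g-1}$ in $C^{(N)}$. The cohomology sequences of $0\to\mathcal O_C\to\mathcal O_C(D)\to\mathcal O_D(D)\to0$, for $D\in P$, give
$$0\to N_{P/C^{(N)}}\to H^1(C,\mathcal O_C)\otimes\mathcal O_P\to\mathcal O_P(1)\to0 .$$
Hence $P\cdot P=(-1)^{g-1}$.

Since $P$ is simply connected, its preimage in $Z$ is a disjoint union of copies $\zeta P_1$, for $\zeta\in\mu$. The algebraic class
$$z=\sum_{\zeta\in\mu}\chi(\zeta)^{-1}[\zeta P_1]$$
lies in $\ell$. It is nonzero because $z\cdot P_1=P\cdot P$. Thus $\ell$ is algebraic on $X^N$.

The isomorphism $H^1(X)\to H^1(JX)$ is induced by a divisor class on $X\times JX$. Apply it in each of the $N$ factors and restrict to the diagonal of $(JX)^N$. This sends $\ell$ onto $\det H^1(X,\mathbb C)_\chi$, which is therefore algebraic.

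**Ramified actions.** Every nontrivial stabilizer is generated by the unique involution $\iota\in\mu$. The product of the local monodromies is $1$, so the number of branch points in $X/\mu$ is even. Pair them, and identify the two fibres over each pair equivariantly. This gives a stable curve $X_0$ with a $\mu$-action and normalization $X$.

The stabilizer $\langle\iota\rangle$ of a node acts by $-1$ on both branches, hence trivially on the smoothing parameter of the node. The deformation space of $X_0$ is smooth, and its tangent space surjects equivariantly onto the space of smoothing parameters. Taking invariants, we obtain a $\mu$-equivariant smoothing $X_t$ over a disc, with smooth total space. The nodes are isolated fixed points of $\iota$ in that total space. Thus $\mu$ acts freely on $X_t$ for small $t\ne0$.

Let $P_t\subset H^1(X_t,\mathbb Q)$ be the summand on which $\mu$ acts through faithful characters. The involution $\iota$ acts by $-1$ on $P_t$, while it fixes the class of each vanishing cycle. So $P_t$ has trivial monodromy, and its limit mixed Hodge structure is pure of weight one. The weight-one graded piece of the limit of $H^1(X_t)$ is $H^1(X)$.

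Consequently $P_t$ extends over the disc as a polarized variation of Hodge structure, and $P_0$ is the corresponding summand of $H^1(X,\mathbb Q)$. Apply the free case and Lemma 2.2 to the associated family of abelian varieties. Lemma 2.1(a) transfers algebraicity between these varieties and the Jacobians. ∎

*Proof of Theorem B.* By Lemma 2.1(a), the assertion depends only on the isomorphism class of $\rho$.

First let $\rho=\operatorname{Ind}_H^G\chi$, with $\chi$ one-dimensional. The cyclic group $H/\ker\chi$ acts faithfully on $X=Y/\ker\chi$, with stabilizers of order at most $2$. Let $q:Y\to X$ be the quotient map, and let $g_1,\dots,g_r$ represent $G/H$. The map
$$H^1(X)\to H^1(Y)^{\oplus r},\qquad v\mapsto(g_1q^*v,\dots,g_rq^*v),$$
is an injective morphism of integral Hodge structures. It is therefore induced by a homomorphism $(JY)^r\to JX$. By Frobenius reciprocity it maps $H^1(X,\mathbb C)_{\chi^{-1}}$ onto $M(\rho)$. Proposition 3.1 and Lemma 2.1(a) show that $\det M(\rho)$ is algebraic.

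Now let $\rho$ be arbitrary. Brauer's theorem [Se, §10.5] gives an isomorphism $\rho\oplus\rho'\cong\rho''$, where $\rho'$ and $\rho''$ are direct sums of representations induced from one-dimensional characters of subgroups. The construction $M(\cdot)$ commutes with direct sums. Lemma 2.1(b) shows first that $\det M(\rho')$ and $\det M(\rho'')$ are algebraic, and then that $\det M(\rho)$ is. ∎

## 4. A criterion for large families

### The period domain

All sesquilinear forms are linear in the first variable. Let $M$ be a $2n$-dimensional $K$-vector space with a skew-Hermitian form $\psi$. Suppose that $i\psi$ has signature $(n,n)$ on $M_{\mathbb C}=M\otimes_K\mathbb C$.

Let $D(M)$ be the set of $n$-dimensional subspaces $F\subset M_{\mathbb C}$ on which $i\psi$ is positive definite. It is a complex manifold of dimension $n^2$. Each $F$ defines a Hodge structure on the $\mathbb Q$-vector space $M$ by
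$$H^{1,0}=F\oplus\overline{F^\perp}\subset M_{\mathbb C}\oplus\overline{M_{\mathbb C}}=M\otimes_{\mathbb Q}\mathbb C .$$
It is polarized by $\operatorname{Tr}_{K/\mathbb Q}\psi$, so it is the $H^1$ of an abelian variety $A_F$ of Weil type, defined up to isogeny.

Every abelian variety of Weil type arises in this way. The split ones all arise from a single $(M,\psi)$, the hyperbolic space of dimension $2n$. We write $D_n(K)$ for its domain.

Call $F$ *good* if the Weil classes of $A_F$ are algebraic. Equivalently, $\det M_{\mathbb C}$ is algebraic on $A_F$. The group $U(M)$ of $K$-linear isometries acts by isogenies, so it preserves the good points. By the Cayley transform, $U(M)$ is dense in $U(M_{\mathbb C})\cong U(n,n)$, and the latter group acts transitively on $D(M)$.

### The criterion

Let $V$ be a $K$-vector space with a positive definite Hermitian form $\langle\ ,\ \rangle$. Let $U_1,\dots,U_m$ be nonzero subspaces that span $V$. Let $s_j$ be the involution equal to $-1$ on $U_j$ and to $1$ on $U_j^\perp$, and put $G=\langle s_1,\dots,s_m\rangle$. Define
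$$R=\Big\{(x_j)\in\bigoplus_jU_j:\ \sum_jx_j=0\Big\},\qquad n=\dim_KR .$$
For $I\subset\{1,\dots,m\}$, define a Hermitian form $Q_I$ on $R$ by
$$v_I(x)=\sum_{j\in I}x_j,\qquad Q_I(x,x')=\langle v_I(x),v_I(x')\rangle .$$
A family of nonempty subsets is *nested* if any two members are disjoint or one contains the other.

**Proposition 4.1.** *Suppose that $G$ is finite. Let $\mathcal I$ be a nested family of $k$ subsets such that the forms $Q_I$, $I\in\mathcal I$, are linearly independent over $\mathbb R$. Then $D_n(K)$ contains a $k$-dimensional locally closed complex submanifold consisting of good points.*

*Proof.* **Step 1: the curves.** Let $\mathcal J$ consist of $\mathcal I$, all singletons, and the full set. Choose distinct complex numbers $b_I$ for $I\in\mathcal J$. For small nonzero parameters $t=(t_I)_{I\in\mathcal J}$, put
$$\lambda_I=\prod_{I'\supsetneq I}t_{I'},\qquad o_I=\sum_{I'\supseteq I}\lambda_{I'}b_{I'},$$
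where $I'$ runs over $\mathcal J$. Let $\ell_j\subset\mathbb C$ be the segment with endpoints $o_{\{j\}}\pm\lambda_{\{j\}}t_{\{j\}}$.

Fix a small $\delta>0$, and let $\Delta_I$ be the disc with centre $o_I$ and radius $\delta|\lambda_I|$. When all $t_I$ are small enough, the segments are disjoint. The disc $\Delta_I$ contains the segments with $j\in I$ and misses the others. As $t_I$ turns once around $0$, the segments in $\Delta_I$ make one full rigid turn about $o_I$, and the others stay fixed.

For each $g\in G$, take a copy $\Sigma_g$ of $\mathbb P^1$ cut along the segments. Glue $\Sigma_g$ crosswise to $\Sigma_{gs_j}$ along $\ell_j$. This gives a holomorphic family of connected Galois covers $Y_t\to\mathbb P^1$, branched at the $2m$ endpoints. The group acts by $h\Sigma_g=\Sigma_{hg}$, with stabilizers of order at most $2$.

**Step 2: the Hodge structures.** Put
$$M=(H^1(Y_t,\mathbb Q)\otimes_{\mathbb Q}V)^G=\operatorname{Hom}_G(H_1(Y_t,\mathbb Q),V).$$
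It carries the nondegenerate skew-Hermitian form induced by
$$\psi(u\otimes v,u'\otimes v')=\frac1{|G|}\Big(\int_{Y_t}u\cup u'\Big)\langle v,v'\rangle .$$

Let $\gamma_j$ be the class of the oriented boundary circle of $\Sigma_1$ over $\ell_j$. The circles $g\gamma_j$ cut $Y_t$ into the genus-zero surfaces $\Sigma_g$. They therefore span a Lagrangian subspace $\mathcal L\subset H_1(Y_t,\mathbb Q)$, with defining relations
$$gs_j\gamma_j=-g\gamma_j,\qquad \sum_jg\gamma_j=0\qquad(g\in G).$$
Thus $\operatorname{Hom}_G(\mathcal L,V)=R$. By semisimplicity, the restriction map
$$\pi:M\to R,\qquad \phi\mapsto(\phi(\gamma_j))_j,$$
is surjective. Its kernel $W$ satisfies $W=W^\perp$, because $\mathcal L$ is Lagrangian and $G$-stable. Hence $M$ is hyperbolic of dimension $2n$.

The form $i\psi$ is positive on the $(1,0)$-part $F_t$ of $M_{\mathbb C}$ and negative on the $(0,1)$-part, and these parts are orthogonal. So $F_t\in D(M)\cong D_n(K)$.

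The space $M_{\mathbb C}$ is $M(\rho)$ for the representation $\rho=V\otimes_K\mathbb C$. Moreover $M$ is a direct summand of the rational Hodge structure $H^1(Y_t,\mathbb Q)\otimes_{\mathbb Q}V$, which is the $H^1$ of a power of $JY_t$. Theorem B and Lemma 2.1(a) show that every $F_t$ is good.

**Step 3: monodromy.** The monodromy $T_I$ around $t_I=0$ is the product of the Dehn twists along the $|G|$ lifts of $\partial\Delta_I$. Up to orientation, these lifts have classes $g\gamma_I$, where $\gamma_I=\sum_{j\in I}\gamma_j$. The Picard–Lefschetz formula gives $\pi T_I=\pi$ and
$$\psi(T_I\phi-\phi,\phi')=\pm\frac1{|G|}\sum_{g}\langle\phi(g\gamma_I),\phi'(g\gamma_I)\rangle=\pm Q_I(\pi\phi,\pi\phi').\tag{1}$$
The sign depends only on orientation conventions.

**Step 4: the rank of the period map.** Choose a section $\sigma_0:R\to M$ of $\pi$ with isotropic image. Every $F\in D(M)$ is complementary to $W_{\mathbb C}$, so it is the image of a unique section $\sigma_F:R_{\mathbb C}\to M_{\mathbb C}$. Put
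$$\tau_F(x,x')=-\psi(\sigma_Fx,\sigma_0x').$$
The map $F\mapsto\tau_F$ is a holomorphic chart with values in the sesquilinear forms on $R_{\mathbb C}$. It satisfies
$$2\operatorname{Im}\tau_F(x,x)=i\psi(\sigma_Fx,\sigma_Fx)>0\qquad(x\neq0).\tag{2}$$

Write $t_I=e^{2\pi iz_I}$, and trivialize $M$ over the product of half-planes $\operatorname{Im}z_I>c$, with $c$ large. The period map is a holomorphic function $\tau(z)$. By (1), increasing $z_I$ by $1$ adds $\varepsilon Q_I$ to $\tau$, for a fixed sign $\varepsilon$. Thus
$$\tau(z)=\varepsilon\sum_{I\in\mathcal J}z_IQ_I+f(t),$$
with $f$ holomorphic on a product of punctured discs.

By (2) and the Schwarz–Pick lemma, each function $\tau(z)(x,x)$ is $O(\prod_I\operatorname{Im}z_I)$ on the region $0\le\operatorname{Re}z_I\le1$, $\operatorname{Im}z_I\ge c+1$. So $f$ has at most logarithmic growth in each $t_I$, and it extends holomorphically to the polydisc. It follows that
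$$\frac{\partial\tau}{\partial z_I}=\varepsilon Q_I+2\pi i\,t_I\frac{\partial f}{\partial t_I}\longrightarrow\varepsilon Q_I\qquad(t\to0).$$

Hermitian forms that are independent over $\mathbb R$ are independent over $\mathbb C$ as sesquilinear forms. Take $t$ near $0$ and vary only the $z_I$ with $I\in\mathcal I$. The resulting period map is an immersion, and its values are good by Step 2. ∎

## 5. Eightfolds over $\mathbb Q(\sqrt{-3})$

Let $\omega=e^{2\pi i/3}$, $K=\mathbb Q(\omega)$, and $V=K^6$ with the standard Hermitian form. Let $e_1,\dots,e_4$ be the first four basis vectors. From now on, indices $j$ are read modulo $4$. Consider the ten vectors
$$a_j=e_j-\omega e_{j+1},$$
$$d_1=d_3=\frac{(1,1,1,1,\omega,\bar\omega)}{\omega-1},\qquad d_2=d_4=\frac{(1,1,1,1,\bar\omega,\omega)}{\omega-1},$$
$$c_j=d_j+e_{j-1}+e_j+e_{j+1}=d_j+a_{j-1}-\bar\omega a_j .$$
Each has squared length $2$. For $c_j$, note that all coordinates of $(\omega-1)c_j$ are roots of unity.

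The vectors $a_1,\dots,a_4,d_1,d_2$ form a basis of $V$, and
$$\langle a_j,a_{j+1}\rangle=-\omega,\quad\langle a_j,a_{j+2}\rangle=0,\quad\langle d_k,a_j\rangle=\bar\omega,\quad\langle d_1,d_2\rangle=1 .$$
They therefore span an integral positive definite $\mathbb Z[\omega]$-lattice, which contains the $c_j$. For each of the ten vectors $r$, the reflection $x\mapsto x-\langle x,r\rangle r$ preserves this lattice. The group $G$ generated by these reflections is thus finite. (The vectors are roots of the Coxeter–Todd lattice, whose reflection group is Mitchell's group $G_{34}$ [CS]. We do not need this identification.)

Take the ten lines spanned by these vectors as the subspaces in §4, and label them by the vectors. Then $R$ has dimension $4$. It has coordinates $y_1,\dots,y_4$ in which
$$x_{c_j}=-y_jc_j,\qquad x_{a_j}=(y_{j+1}-\bar\omega y_j)a_j,\qquad x_{d_j}=(y_j+y_{j+2})d_j .$$

The $(j,k)$ *entry* of $Q_I$ means the coefficient of $y_j\bar y_k$ in $\|v_I\|^2$. The following sixteen subsets form a nested family.

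| $I$ | Range | $v_I$ | Entry | Value |
|---|---|---|---|---|
| $\{c_j\}$ | $1\le j\le4$ | $-y_jc_j$ | $(j,j)$ | $2$ |
| $\{a_j\}$ | $1\le j\le4$ | $(y_{j+1}-\bar\omega y_j)a_j$ | $(j,j+1)$ | $-2\bar\omega$ |
| $\{a_j,c_j\}$ | $1\le j\le4$ | $-y_j(d_j+a_{j-1})+y_{j+1}a_j$ | $(j,j+1)$ | $\omega-\bar\omega$ |
| $\{d_j\}$ | $j=1,2$ | $(y_j+y_{j+2})d_j$ | $(j,j+2)$ | $2$ |
| $\{a_j,c_j,d_j\}$ | $j=1,2$ | $-y_ja_{j-1}+y_{j+1}a_j+y_{j+2}d_j$ | $(j,j+2)$ | $-\omega$ |

The first row spans the diagonal forms. For each $j$, the forms in the second and third rows involve only $y_j$ and $y_{j+1}$, and their $(j,j+1)$ entries are independent over $\mathbb R$. So the first twelve forms are a basis of
$$\mathcal T=\{\text{Hermitian forms whose }(1,3)\text{ and }(2,4)\text{ entries vanish}\}.$$

For $j=1,2$, the forms in the last two rows do not involve $y_{j+3}$. Their $(j+1,j+3)$ entries therefore vanish, while their $(j,j+2)$ entries are independent over $\mathbb R$. Hence all sixteen forms are independent.

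*Proof of Theorem A(1).* By Proposition 4.1, the 16-dimensional domain $D_4(K)$ contains a nonempty open set of good points. Every $U(M)$-orbit is dense, so it meets this set. Hence every point is good. ∎

The proof also shows that every such eightfold is isogenous to the abelian variety attached in §4 to a $G$-cover of $\mathbb P^1$ with twenty branch points.

## 6. Sixfolds of arbitrary discriminant

For sixfolds, a hypersurface of good eightfolds is enough.

**Proposition 6.1.** *Suppose that $D_4(K)$ contains a 15-dimensional locally closed complex submanifold $Z$ of good points. Then the Weil classes are algebraic on every abelian sixfold of Weil type with field $K$.*

*Proof.* Let the sixfold correspond to $F_6\in D(M_6)$, and let $-\delta$, with $\delta>0$, represent its discriminant. Choose a two-dimensional space $M_2$ of signature $(1,1)$ and discriminant $-\delta$. Then $M=M_6\perp M_2$ has signature $(4,4)$ and trivial discriminant, so it is hyperbolic. Its domain $D(M)\cong D_4(K)$ contains the curve
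$$C=\{F_6\oplus F_2:\ F_2\in D(M_2)\}.$$

The group $U(4,4)$ acts transitively on $D(M)$. The stabilizer $U(4)\times U(4)$ of a point $F$ acts irreducibly on the tangent space $\operatorname{Hom}(F,F^\perp)$. So there is a $g\in U(4,4)$ for which $gZ$ meets $C$ transversally at some point. This intersection persists under small changes of $g$. By density we may take $g\in U(M)$.

Some point $F_6\oplus F_2$ is therefore good. That is, $\det(M_{6,\mathbb C}\oplus M_{2,\mathbb C})$ is algebraic on $A_{F_6}\times A_{F_2}$. The Weil classes of the surface $A_{F_2}$ are algebraic by the Lefschetz $(1,1)$ theorem. By Lemma 2.1(b), $\det M_{6,\mathbb C}$ is algebraic. ∎

*Proof of Theorem A(2).* For $K=\mathbb Q(\sqrt{-3})$, apply Proposition 6.1 and Theorem A(1). For $K=\mathbb Q(i)$, it suffices to satisfy Proposition 4.1 with $n=4$ and $k=15$.

Let $V=K^8$ with the standard Hermitian form, and take the following roots of the standard $E_8$ lattice:
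$$
\begin{aligned}
a_1&=(1,1,0,0,0,0,0,0), & c_1&=(1,0,0,1,0,0,0,0),\\
a_2&=(1,0,0,0,1,0,0,0), & c_2&=(-1,0,0,0,0,-1,0,0),\\
a_3&=\tfrac12(1,-1,1,-1,1,-1,1,-1), & c_3&=\tfrac12(1,-1,-1,-1,1,-1,-1,-1),\\
a_4&=(1,0,1,0,0,0,0,0), & c_4&=\tfrac12(1,-1,1,-1,1,1,1,1).
\end{aligned}
$$
Our nine subspaces are the eight lines spanned by these roots, together with the kernel $U_0$ of
$$p:V\to K^4,\qquad p(v)=(v_1+iv_2,\ v_3+iv_4,\ v_5+iv_6,\ v_7+iv_8).$$

The involution attached to $U_0$ is $-i\Phi$, where $\Phi(v)=(-v_2,v_1,\dots,-v_8,v_7)$. The map $\Phi$ is a signed permutation with four sign changes, so it lies in $W(E_8)$. Hence $G\subset\langle i\rangle\cdot W(E_8)$ is finite.

The vectors $p(a_j)$ form a basis of $K^4$. The nine subspaces therefore span $V$, and $\dim R=4$. Put $(\epsilon_1,\epsilon_2,\epsilon_3,\epsilon_4)=(i,i,1,i)$. Applying $p$ shows that
$$w_j:=-c_j+\epsilon_ja_{j-1}-ia_j\in U_0 .$$
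So $R$ has coordinates $y_1,\dots,y_4$ in which
$$x_{c_j}=-y_jc_j,\qquad x_{a_j}=(\epsilon_{j+1}y_{j+1}-iy_j)a_j,\qquad x_0=-\sum_jy_jw_j .$$

Write $P_j=\{a_j,c_j\}$. Consider the nested family of fifteen subsets
$$\{c_j\},\quad\{a_j\},\quad P_j\quad(1\le j\le4),\qquad P_1\cup P_2,\quad P_3\cup P_4,\quad\{0\}.$$

The sets $\{c_j\}$ give the diagonal forms. The forms of $\{a_j\}$ and $P_j$ involve only $y_j$ and $y_{j+1}$. Their $(j,j+1)$ entries are, respectively,
$$-2i\,\bar\epsilon_{j+1}\qquad\text{and}\qquad-(\langle c_j,a_j\rangle+2i)\,\bar\epsilon_{j+1}.$$
These are independent over $\mathbb R$, since $\langle c_j,a_j\rangle=\pm1$. The first twelve forms are thus again a basis of $\mathcal T$.

The other three forms have the following entries.

| $I$ | $(1,3)$ entry | $(2,4)$ entry |
|---|---|---|
| $P_1\cup P_2$ | $\langle-c_1-ia_1,\ a_2\rangle=-1-i$ | $0$ |
| $P_3\cup P_4$ | $\langle ia_4,\ -c_3-ia_3\rangle=-1$ | $0$ |
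| $\{0\}$ | not needed | $\langle w_2,w_4\rangle=-2+2i$ |

They are independent over $\mathbb R$ modulo $\mathcal T$. All fifteen forms are therefore independent, and Propositions 4.1 and 6.1 complete the proof. ∎

## 7. The Hodge conjecture for powers

**Lemma 7.1.** *Let $A$ be an abelian variety. Let $\Gamma$ be a subgroup of its complexified Hodge group which is a product of groups $SL$, $SO$ and $Sp$. Suppose that:*

- *$H^1(A,\mathbb C)=\bigoplus_\nu M_\nu$, where each $M_\nu$ is the standard representation of one factor, or its dual;*
- *every $\Gamma$-endomorphism of $H^1(A,\mathbb C)$ comes from $\operatorname{End}(A)\otimes\mathbb C$;*
- *every $\det M_\nu$ is algebraic.*

*Then the Hodge conjecture holds for all powers of $A$.*

*Proof.* Since $\Gamma$ is reductive, a Hodge class of degree $N$ on $A^k$ is a sum of pullbacks, along homomorphisms $A^k\to A^N$, of $\Gamma$-invariant tensors in $H^1(A,\mathbb C)^{\otimes N}$. By the first fundamental theorem of invariant theory, these tensors are generated by two kinds of invariants, using tensor products, permutations, and $\Gamma$-endomorphisms in each slot.

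The first kind consists of the invariants of degree two. The polarization identifies them with $\Gamma$-endomorphisms, so they are algebraic.

The second kind consists of the determinant tensors in $M_\nu^{\otimes\dim M_\nu}$. Each is a Künneth component of the pullback of $\det M_\nu$ under the addition map. These components are algebraic, because multiplication by integers on the factors separates them. ∎

*Proof of Corollary C.* (1) The Hodge group of a very general member is the special unitary group [W, vG1]. Its complexification $SL(H_+)$ acts on $H_+\oplus H_-$ as the standard representation plus its dual. Apply Theorem A and Lemma 7.1.

(2) Let $Y$ be the cover. Landesman–Litt–Sawin [LLS] prove that, when the genus of the base is large in terms of $G$, the connected algebraic monodromy group $\Gamma$ is the derived group of the centralizer of $G$ in $Sp(H^1(Y,\mathbb C))$. For a very general base curve, $\Gamma$ lies in the Hodge group [A].

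This group is a product of groups $SL$, $SO$ and $Sp$. They act by their standard representations, or the duals of these, on the spaces $M(\rho)$ with $\rho$ irreducible. For large genus these $\Gamma$-modules are irreducible and pairwise non-isomorphic, so all $\Gamma$-endomorphisms of $H^1(Y,\mathbb C)$ come from $\mathbb C[G]$.

The space $H^1(Y,\mathbb C)$ is a direct sum of images of the $M(\rho)$ under coordinate projections. These images have algebraic determinants by Theorem B and Lemma 2.1(a). Lemma 7.1 gives the Hodge conjecture for all powers of $JY$. It follows for $Y^k$, because $H^*((JY)^k,\mathbb Q)\to H^*(Y^k,\mathbb Q)$ is a surjection of polarizable Hodge structures. ∎
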